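\documentclass[letterpaper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\CP}{\mathrm{CP}}
\newcommand{\CVP}{\mathrm{GapCVP}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title{Lexicographic weights let Lov\'asz--Schrijver\\ simulate Cutting Planes in degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cutting Planes and the Lov\'asz--Schrijver calculus certify that a binary program is
infeasible, the first by rounding inequalities and the second by multiplying them by
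variables. In 2002, Grigoriev, Hirsch and Pasechnik simulated Cutting Planes in the
bounded-degree Lov\'asz--Schrijver calculus under two provisos: the calculus receives an
additional division rule, and the coefficients are polynomially bounded. They asked whether
the bound on the coefficients can be relaxed. We remove both provisos. The plain calculus of
degree three, $\LS^3$, polynomially simulates Cutting Planes and split cuts with arbitrary
coefficients. The proof uses weights resembling the lexicographic weights that Verdugo, Verschae and Wiese used
to break symmetries in makespan scheduling. It also shows that squares, products, division and
rounding can all be eliminated from bounded-degree derivations by tripling the degree. We then
apply this to interpolation. If $\LS^3$ has feasible interpolation, then the closest vector
problem in dimension $n$ with gap $9\sqrt n$ has polynomial-size circuits in the worst case.
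The degree is optimal, since Pudl\'ak proved feasible interpolation in degree two.
\end{abstract}

\tableofcontents

\section{Introduction}

There are two classical ways of using integrality to strengthen the linear relaxation of a
binary program. One can \emph{round} an inequality with integer coefficients, following Gomory
and Chv\'atal. Or one can \emph{multiply} inequalities by variables and use $x^2=x$, following
Lov\'asz and Schrijver~\cite{LS91}. When the cost is measured in rounds, rounding can be far
more efficient. For odd $n$, two roundings refute $x_1+\cdots+x_n=n/2$, while even Sum of
Squares needs degree $\Omega(n)$~\cite{Gri01}. However, a derivation with many rounds may still
be short if it keeps few inequalities from each round and reuses them. This article compares
the two methods by the \emph{size} of their derivations.

\paragraph{The two proof systems.}
\emph{Cutting Planes} ($\CP$)~\cite{CCT87} derives linear inequalities by non-negative
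combinations and rounding. Its coefficients are written in binary, so they can be exponentially
large in the size of the derivation. The calculus $\LS^d$~\cite{GHP02} derives polynomial
inequalities of degree at most $d$ by non-negative combinations and multiplication by $x$ or
$1-x$. It has no rounding, no axioms for squares and no extension variables. The case $d=2$ is
the original Lov\'asz--Schrijver calculus.

\paragraph{Simulating Cutting Planes.}
Grigoriev, Hirsch and Pasechnik~\cite{GHP02} proved that the bounded-degree calculus,
\emph{extended with a division rule}, polynomially simulates $\CP$ \emph{with polynomially
bounded coefficients}. They left open whether the condition on the coefficients can be relaxed.
Our first result shows that neither this condition nor the extra rule is needed.

\begin{theorem}\label{thm:simulation}
There is a polynomial-time algorithm that transforms every $\CP$ derivation, with arbitrary
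coefficients written in binary, into an $\LS^3$ derivation of the same inequality from the same
premises. This remains true if the derivation also uses split cuts.
\end{theorem}

Since $\CP$ does not polynomially simulate $\LS^2$~\cite{OP19}, it follows that $\LS^3$ is
strictly stronger than $\CP$. We deduce the theorem from a statement for every fixed degree,
Theorem~\ref{thm:rules}, which also eliminates the rules for squares, products and division.

\paragraph{Lexicographic weights.}
Our proof resembles the symmetry breaking technique of Verdugo, Verschae and
Wiese~\cite{VVW} for makespan scheduling. They describe the jobs on a machine by small counts
$D_1,\ldots,D_s$ and pack the counts into one linear form $\sum_q B^{s-q}D_q$. For a large base
$B$, this form orders the count vectors lexicographically. Conditioning on variables can then
make the counts integral in stages, starting with the most significant one.

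In our setting, expanding the coefficients in binary presents \emph{every} integer
linear form as such a weighted sum of small counts, with base two. The base is now too small
for the order to be exactly lexicographic. Nevertheless, when a form in $n$ variables is
compared with a threshold, at most $n$ values of each weighted prefix leave the comparison
undecided. We therefore condition on the counts in stages and remember only the current value
of the prefix. This information is one linear equation $u=0$, which a quadratic inequality can
carry as a penalty term $Ku^2$.

\paragraph{Feasible interpolation.}
A proof system has \emph{feasible interpolation} if every short refutation of
$\Phi(z,x)\wedge\Psi(z,y)$ yields a small circuit that, given $z$, names an unsatisfiable
conjunct. This property is one of the main tools for proving lower bounds. Pudl\'ak established it for
$\CP$~\cite{Pud97} and for $\LS^2$~\cite{Pud99}. Its monotone version fails in degree
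four~\cite{GHP02}, but to our knowledge the general version was open for every fixed degree
$d\ge3$. Our second result answers this question under a worst-case assumption on lattices.
Let $\CVP_\gamma$ be the problem of deciding whether a point is at distance at most $r$ or more
than $\gamma r$ from a lattice in $\RR^n$.

\begin{theorem}\label{thm:interpolation}
If $\LS^3$ has feasible interpolation for CNF formulas, then $\CVP_{9\sqrt n}$ has
polynomial-size circuits.
\end{theorem}

Some assumption is necessary to rule out feasible interpolation, because every proof system has
it if $\mathrm{NP}\subseteq\mathrm{P/poly}$. The proof also gives a consequence in degree two.
A system is \emph{weakly automatable} if some polynomial-time algorithm, given a CNF and a
number $S$ in unary, accepts when the CNF has a refutation of size at most $S$ and rejects when
it is satisfiable~\cite{AB04}.

\begin{corollary}\label{cor:automatable}
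If $\LS^2$ is weakly automatable, then $\CVP_{9\sqrt n}$ can be solved in polynomial time.
\end{corollary}

We prove no lower bound on the size of $\LS^3$ refutations. Theorem~\ref{thm:interpolation}
indicates that such a bound will need a method other than interpolation.

\subsection{Related work}

\paragraph{Upper bounds.}
The closest earlier work is~\cite{GHP02}. It derives the inequalities $(g-j)(g-j-1)\ge0$ by
adding one variable at a time, at a cost polynomial in the magnitude of the coefficients of
$g$. We reuse that step as identity~\eqref{eq:add}. Systems that can name the bits of a sum are
known to simulate Cutting Planes. These include Extended Frege~\cite{CCT87},
Frege~\cite{Goe90}, and versions of polynomial calculus with extension variables~\cite{IMP20}.
Other simulations involving Cutting Planes are studied in~\cite{HK06,FGI21,HS26}. Comparing a
weighted sum with a threshold through the binary digits of the weights is a known device for
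monotone circuits~\cite{BW06} and for encodings of pseudo-Boolean constraints~\cite{ANO12}.
Those constructions introduce gates or auxiliary variables, which $\LS^3$ does not allow.

\paragraph{Lower bounds.}
Tree-like Lov\'asz--Schrijver refutations of $x_1+\cdots+x_n=n/2$ have exponential
size~\cite{GHP02}; see also~\cite{PS12}. Hence the reuse of lines is essential in
Theorem~\ref{thm:simulation}. Recently, de Rezende et al.~\cite{REGR26} proved superpolynomial
bounds for tree-like semantic systems with bounded line size, and Sheshadri~\cite{She26}
announced exponential bounds for dag-like Lov\'asz--Schrijver proofs with squares.

\paragraph{Interpolation and cryptography.}
Static Sum of Squares has feasible interpolation~\cite{Hak20}. Under cryptographic
assumptions, the property fails for Extended Frege~\cite{KP98},
$\mathrm{TC}^0$-Frege~\cite{BPR00} and bounded-depth Frege~\cite{BDG04}. Arteche, Carenini and
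Gray~\cite{ACG24} used lattice assumptions for this purpose in $\mathrm{TC}^0$-Frege. Our
formulas express a variant of the certificates of Aharonov and Regev~\cite{AR05}. Our degree
reduction names conjunctions by new variables, as Atserias and Bonet~\cite{AB04} do for
resolution.

\section{Preliminaries: Lov\'asz--Schrijver Derivations}\label{sec:prelim}

We work with polynomials in $\QQ[x_1,\ldots,x_n]$, written as lists of monomials with
coefficients in binary. We write $f\equiv g$ if $f$ and $g$ agree on $\{0,1\}^n$. An
\emph{integer polynomial} is one with integer coefficients, and $\|f\|_1$ is the sum of the
absolute values of the coefficients of $f$. We identify the inequality $f\ge0$ with the
polynomial $f$. The \emph{equation} $f=0$ is the pair $f,-f$. A clause with literals
$l_1,\ldots,l_k$ is the polynomial $l_1+\cdots+l_k-1$, where $\neg x$ stands for $1-x$.

\medskip
\noindent{\it Derivations.}
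An $\LS^D$ derivation from a set of premises is a sequence of polynomials of degree at most
$D$, called \emph{lines}. Each line is one of the following:
\begin{enumerate}
\item[(LS.1)] a premise, or one of the axioms $x_i$, $1-x_i$ and $x_i^2-x_i$;
\item[(LS.2)] a non-negative rational combination of two earlier lines;
\item[(LS.3)] an earlier line multiplied by $x_i$ or by $1-x_i$.
\end{enumerate}
A \emph{refutation} is a derivation of $-1$. The \emph{size} is the total bit length, including
the multipliers. Throughout, $D$ is a constant. We say that $h$ is \emph{derivable in degree
$D$} from given premises if an $\LS^D$ derivation can be constructed in time polynomial in $n$
and in the bit length of the polynomials and numbers involved.

\medskip
\noindent{\it Rounding and split cuts.}
A $\CP$ derivation has linear lines. It uses the premises, the axioms $x_i$ and $1-x_i$, rule
(LS.2), and the \emph{rounding rule}
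\begin{equation}\label{eq:round}
\text{from } g+\theta \text{ infer } g,
\end{equation}
where $g$ is an integer polynomial and $0\le\theta<1$ is rational. The \emph{split rule} is
\begin{equation}\label{eq:split}
\text{from } h+\alpha(g+1) \text{ and } h-\beta g \text{ infer } h,
\end{equation}
where $g$ is an integer polynomial and $\alpha,\beta\ge0$ are rational. The first premise gives
$h\ge0$ when $g\le-1$, and the second gives it when $g\ge0$. By Farkas' lemma, every split cut
for a polytope arises in this way from two valid inequalities. Rounding is the case $h=g$,
$\beta=1$ and $\alpha=\theta/(1-\theta)$, where the premises are $(g+\theta)/(1-\theta)$ and $0$.

\medskip
\noindent{\it Terms and conic polynomials.}
A \emph{term} is a polynomial $m$ or $1-m$, where $m$ is a non-constant square-free monomial.
Terms take values in $\{0,1\}$ on the hypercube. A polynomial is \emph{$d$-conic} if it is given
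as a non-negative combination of $1$ and of terms of degree at most $d$. If $q$ is square-free
of degree at most $d$ and $K\ge\|q\|_1$, then $K+q$ and $K-q$ are $d$-conic. To see this,
replace each summand $-am$ with $a>0$ by $a(1-m)-a$.

\begin{lemma}\label{lem:basic}
Let $p$ be a polynomial of degree at most $e$.
\begin{enumerate}
\item[$(a)$] If $p'\equiv p$ and $\deg p'\le e$, then $p'$ is derivable from $p$ in degree $e$.
\item[$(b)$] If $P$ is $d$-conic, then $P$ is derivable without premises in degree $d$, and
$Pp$ is derivable from $p$ in degree $d+e$.
\item[$(c)$] For every polynomial $q$, the equation $qp=0$ is derivable from $p=0$ in degree
$e+\deg q$.
\item[$(d)$] Suppose that $p$ and a set of clauses involve at most $k$ variables in total,
where $k\ge e$ is a constant. If $p$ vanishes on every assignment that satisfies the clauses,
then $p=0$ is derivable from them in degree $k+1$.
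\end{enumerate}
\end{lemma}

\begin{proof}
We have $1=x_1+(1-x_1)$ and $1-x_1\cdots x_r=\sum_{i\le r}x_1\cdots x_{i-1}(1-x_i)$, which gives
$(b)$. For $(c)$, multiply $p$ and $-p$ by each monomial of $q$ and combine. The equation
$x_i^2-x_i=0$ consists of an axiom and the product $x_i(1-x_i)$. Since $p'-p$ is a linear
combination of polynomials $m(x_i^2-x_i)$ of degree at most $e$, with $m$ a monomial, $(a)$
follows from $(c)$.

For $(d)$, let $\chi_a$ be the product of $k$ literals that indicates the assignment $a$. Then
$p\equiv\sum_a p(a)\chi_a$, where $a$ ranges over the assignments that falsify some clause. If
$a$ falsifies the clause $C$, then $\chi_aC\equiv-\chi_a$. Thus $\chi_a=0$ is derivable for
each such $a$, and so is $p=0$.
\end{proof}

We use part $(a)$ without further mention, and we replace polynomials by their square-free
representatives when convenient.

\section{Upper Bound: Lexicographic Weights Replace Rounding}\label{sec:upper}

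In this section we prove the following theorem, which contains Theorem~\ref{thm:simulation}.

\begin{theorem}\label{thm:rules}
Fix $d\ge1$. Let $f$ and $g$ have degree at most $d$, and let $h$ have degree at most $2d$. The
following are derivable in degree $3d$.
\begin{enumerate}
\item[$(a)$] {\rm Squares:} $g^2$, without premises. If $g$ is an integer polynomial, also
$g^2+g$ and $g^2-g$.
\item[$(b)$] {\rm Splits:} $h$ from $h+\alpha(g+1)$ and $h-\beta g$, if $g$ is an integer
polynomial and $\alpha,\beta\ge0$.
\item[$(c)$] {\rm Products:} $fg$ from $f$ and $g$.
\item[$(d)$] {\rm Division:} $g$ from $fg$ and $f-\varepsilon$, if $\varepsilon>0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
Replace each application of~\eqref{eq:round} or~\eqref{eq:split} by the derivation of
Theorem~\ref{thm:rules}$(b)$ with $d=1$. Each replacement ends with exactly the original
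conclusion, and its size is polynomial in $n$ and the size of that one inference. The total
size is therefore polynomial.
\end{proof}

\noindent{\it Roadmap.}
In Subsection~\ref{sub:states} we split the comparison of $g$ with zero into polynomially many
cases, each given by one equation. In Subsection~\ref{sub:cases} we state two lemmas that
justify this case analysis inside the calculus, and we deduce Theorem~\ref{thm:rules}. The
lemmas are proved in Subsection~\ref{sub:lemmas}.

\subsection{Counts, prefixes and states}\label{sub:states}

Let $g$ be a square-free integer polynomial of degree at most $d$. Using the term $1-m$ for
each monomial $m$ with a negative coefficient, we can write
\begin{equation}\label{eq:normal}
g=\sum_{i=1}^N a_i\tau_i-c,
\end{equation}
where the $\tau_i$ are terms, $c\in\ZZ$, and the $a_i$ are positive integers with at most $s$
binary digits. For $0\le k<s$, the \emph{count} $D_k$ is the sum of those $\tau_i$ for which
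digit $k$ of $a_i$ is one. Then $g+c=\sum_k2^kD_k$. For $0\le k\le s$, define the \emph{prefix}
and the \emph{remainder}
\[
T_k=\sum_{l=k}^{s-1}2^{l-k}D_l,\qquad R_k=\sum_{l=0}^{k-1}2^lD_l.
\]
They satisfy
\begin{equation}\label{eq:prefix}
T_s=0,\qquad T_k=2T_{k+1}+D_k,\qquad g+c=2^kT_k+R_k.
\end{equation}
Both $R_k$ and $N(2^k-1)-R_k=\sum_{l<k}2^l(N-D_l)$ are $d$-conic.

\begin{definition}[State]
A \emph{state} is a pair $(k,j)$ with $0\le k\le s$ and $j\in\ZZ$. It stands for the case
$T_k=j$, and $k$ is its \emph{level}. The state is \emph{positive} if $2^kj\ge c$,
\emph{negative} if $2^kj+N(2^k-1)\le c-1$, and \emph{open} otherwise.
\end{definition}

No state of level $0$ is open. The \emph{children} of an open state $(k+1,j)$ are the states
$(k,2j+i)$ with $0\le i\le N$. A state is \emph{reachable} if it is the root $(s,0)$ or a child
of a reachable open state. A \emph{leaf} of $g$ is a reachable state that is not open. To a
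leaf $\omega=(k,j)$ we attach the integer polynomial
\[
u_\omega=\begin{cases}\phantom{-}2^k(T_k-j)&\text{if $\omega$ is positive,}\\
-2^k(T_k-j)&\text{if $\omega$ is negative.}\end{cases}
\]

\begin{proposition}\label{prop:leaves}
There are at most $3Ns+1$ reachable states. For every leaf $\omega$ there is a $d$-conic
polynomial $P_\omega$ such that
\[
g=P_\omega+u_\omega\ \text{ if $\omega$ is positive},\qquad
-1-g=P_\omega+u_\omega\ \text{ if $\omega$ is negative}.
\]
All these objects can be computed in polynomial time.
\end{proposition}

\begin{proof}
A state $(k,j)$ is open exactly when $c-N(2^k-1)\le 2^kj\le c-1$. This range contains at most
$N$ multiples of $2^k$. Hence the open states of one level have at most $N$ consecutive values
of $j$, and together they have at most $3N$ children.

For a positive leaf take $P_\omega=(2^kj-c)+R_k$. For a negative leaf take
\[
P_\omega=\big(c-1-2^kj-N(2^k-1)\big)+\big(N(2^k-1)-R_k\big).
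\]
These polynomials are $d$-conic, and the identities follow from~\eqref{eq:prefix}.
\end{proof}

\begin{example}
Let $g=5x_1+3x_2+6x_3-8$. The counts are $D_2=x_1+x_3$, $D_1=x_2+x_3$ and $D_0=x_1+x_2$, so
$T_2=x_1+x_3$ and $T_1=2x_1+x_2+3x_3$. The state $(2,2)$ is positive and the state $(1,2)$ is
negative. The corresponding identities are
\[
g=(x_1+3x_2+2x_3)+4(T_2-2),\qquad -1-g=(3-x_1-x_2)-2(T_1-2).
\]
The state $(1,3)$ is open, so in that case we go on to the count $D_0$.
\end{example}

\subsection{Case analysis: Proof of Theorem~\ref{thm:rules}}\label{sub:cases}

The first lemma says that an integer polynomial takes no value strictly between zero and one.
The second says that an inequality holds if it holds at every leaf, where the assumption
$u_\omega=0$ is expressed by a penalty.

\begin{lemma}\label{lem:integral}
For every integer polynomial $g$ of degree at most $d$, the polynomial $g^2-g$ is derivable in
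degree $3d$ without premises.
\end{lemma}

\begin{lemma}\label{lem:merge}
Let $g$ be an integer polynomial of degree at most $d$, let $\deg h\le2d$, and let $K\in\QQ$.
Then $h$ is derivable in degree $3d$ from the polynomials $h+Ku_\omega^2$, where $\omega$ ranges
over the leaves of $g$.
\end{lemma}

Together they allow us to reason at each leaf modulo its equation.

\begin{proposition}\label{prop:cases}
Let $g$ and $h$ be as in Lemma~\ref{lem:merge}. For every leaf $\omega$ of $g$, let $q_\omega$
be a polynomial of degree at most $d$. Then $h$ is derivable in degree $3d$ from the polynomials
$h-q_\omega u_\omega$.
\end{proposition}

\begin{proof}
Let $K=\max_\omega\|q_\omega\|_1$. Fix a leaf and write $q=q_\omega$ and $u=u_\omega$.
Lemma~\ref{lem:integral}, applied to $u$ and to $-u$, gives $u^2-u$ and $u^2+u$. Since $K\pm q$
are $d$-conic, Lemma~\ref{lem:basic}$(b)$ gives, in degree $3d$,
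\[
\tfrac12(K+q)(u^2+u)+\tfrac12(K-q)(u^2-u)=Ku^2+qu.
\]
Adding the premise $h-qu$ yields $h+Ku^2$. Now apply Lemma~\ref{lem:merge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rules}]
For the square in $(a)$, and in $(c)$ and $(d)$, we may multiply $g$ by a positive integer. So
we assume throughout that $g$ is an integer polynomial. Part $(a)$ follows from
Lemma~\ref{lem:integral} for $g$ and $-g$, since $g^2$ is the average of $g^2-g$ and $g^2+g$.

For the other parts we use Proposition~\ref{prop:cases}. Fix a leaf $\omega$ of $g$, and write
$P=P_\omega$ and $u=u_\omega$. It suffices to derive the conclusion minus $qu$, for some $q$ of
degree at most $d$.

$(b)$ At a positive leaf we derive $(h-\beta g)+\beta P=h-\beta u$. At a negative leaf we derive
$(h+\alpha(g+1))+\alpha P=h-\alpha u$.

$(c)$ At a positive leaf we derive $Pf=fg-fu$. At a negative leaf we derive $g+P=-1-u$. Let
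$H=\|fg\|_1$, so that the square-free representative of $H+fg$ is $2d$-conic. We obtain
\[
(H+fg)+H(-1-u)=fg-Hu.
\]

$(d)$ At a positive leaf we derive $P=g-u$. At a negative leaf we first derive
$f=(f-\varepsilon)+\varepsilon$, and then
\[
Pf+fg+(f-\varepsilon)=-\varepsilon-fu.
\]
With $H=\|g\|_1$ we obtain $(H+g)+(H/\varepsilon)(-\varepsilon-fu)=g-(Hf/\varepsilon)u$.
\end{proof}

\subsection{Conditioning in stages: Proofs of Lemmas~\ref{lem:integral} and~\ref{lem:merge}}
\label{sub:lemmas}

Both proofs use the following step. If $\tau$ is a term of degree at most $d$, and $p_0,p_1$
have degree at most $2d$, then $(1-\tau)p_0+\tau p_1$ is derivable from $p_0$ and $p_1$ in
degree $3d$. This is a case of Lemma~\ref{lem:basic}$(b)$.

\begin{proof}[Proof of Lemma~\ref{lem:integral}]
For a polynomial $U$ and $v\in\ZZ$, let $Q(U,v)=(U-v)(U-v-1)$. Considering the two values of a
term $\tau$, we see that
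\begin{equation}\label{eq:add}
Q(U+\tau,v)\equiv(1-\tau)\,Q(U,v)+\tau\,Q(U,v-1).
\end{equation}
Expanding both sides as polynomials in $U-m$, we also have
\begin{equation}\label{eq:double}
\begin{aligned}
Q(2U,2m)&=3\,Q(U,m)+Q(U,m-1),\\
Q(2U,2m+1)&=3\,Q(U,m)+Q(U,m+1).
\end{aligned}
\end{equation}
Let $J_k=\{j\in\ZZ:|j-c/2^k|\le N+2\}$. We derive $Q(T_k,j)$ for all $j\in J_k$, in stages
$k=s,s-1,\ldots,0$. For $k=s$, the polynomial $Q(0,j)=j(j+1)$ is a non-negative constant.

Suppose that stage $k+1$ is complete. Let $v$ be an integer with $|v-c/2^k|\le2N+2$.
By~\eqref{eq:double}, $Q(2T_{k+1},v)$ is a non-negative combination of polynomials
$Q(T_{k+1},m)$ with $|m-v/2|\le1$. Every such $m$ satisfies $|m-c/2^{k+1}|\le N+2$, so we can
derive $Q(2T_{k+1},v)$. Now add the at most $N$ terms of $D_k$ one at a time,
using~\eqref{eq:add}. Each addition removes only the smallest integer from the interval of
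available values $v$. At the end we have $Q(T_k,j)$ for all $j\in J_k$.

Finally, $c\in J_0$ and $Q(T_0,c)=g^2-g$. We applied~\eqref{eq:add} and~\eqref{eq:double} a
total of $O(sN^2)$ times. The coefficients of each $Q(U,v)$ used have
$O(s+\log(N+|c|+2))$ bits, so the size is polynomial.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
We derive
\[
F(k,j)=h+K4^k(T_k-j)^2
\]
for every reachable state $(k,j)$, in order of increasing level. For a leaf, $F(k,j)$ is a
premise. Let $(k+1,j)$ be reachable and open, and let $\sigma_1,\ldots,\sigma_r$ be the terms of
$D_k$, where $r\le N$. For $0\le i\le r$ and $2j\le v\le2j+i$, define
\[
G(i,v)=h+K4^k\big(2T_{k+1}+\sigma_1+\cdots+\sigma_i-v\big)^2.
\]
Each $G(r,v)$ equals $F(k,v)$ for a child $(k,v)$, so it has been derived. Considering the two
values of $\sigma_{i+1}$, we have
\[
G(i,v)\equiv(1-\sigma_{i+1})\,G(i+1,v)+\sigma_{i+1}\,G(i+1,v+1).
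\]
Hence we can derive all $G(i,v)$ for $i=r-1,\ldots,0$. The last one is $G(0,2j)=F(k+1,j)$.

At the root we obtain $F(s,0)=h$, because $T_s=0$. There are at most $Ns$ open states, and each
takes $O(N^2)$ steps. The explicit formula for $G(i,v)$ shows that it has polynomial bit length.
\end{proof}

\section{Lower Bound: Lattices are Hard for Interpolation}\label{sec:lower}

Let $\Phi(z,x)$ and $\Psi(z,y)$ be CNF formulas that share only the variables $z$. An
\emph{interpolant} is a Boolean circuit on $z$ that outputs $1$ whenever $\Phi(z,\cdot)$ is
satisfiable and $0$ whenever $\Psi(z,\cdot)$ is satisfiable. Feasible interpolation means that
if $\Phi\wedge\Psi$ has a refutation of size $S$, then it has an interpolant of size polynomial
in $S$ and the size of the formulas.

In this section $n$ denotes the dimension of a lattice, and $\|\cdot\|$ is the Euclidean norm.
An instance of $\CVP_\gamma$ consists of a non-singular matrix $B\in\ZZ^{n\times n}$, a target
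$t\in\ZZ^n$ and an integer $r\ge1$. Let $L=B\ZZ^n$. The instance is \emph{close} if
$\dist(t,L)\le r$ and \emph{far} if $\dist(t,L)>\gamma r$, and the task is to distinguish these
cases. We fix $\gamma=9\sqrt n$. We assume $n\ge5$, since the problem is solvable in polynomial
time in fixed dimension.

\medskip
\noindent{\it Roadmap.}
In Subsection~\ref{sub:witness} we describe close and far instances by two polynomial systems,
and we refute their union using Theorem~\ref{thm:rules}. In Subsection~\ref{sub:cnf} we turn the
systems into CNF formulas and lower the degree to three.

\subsection{Witnesses for close and far instances}\label{sub:witness}

For a full-rank lattice $\Lambda\subseteq\RR^n$, the dual lattice $\Lambda^*$ consists of the
vectors that have an integer inner product with every vector of $\Lambda$. For a countable set
$X\subseteq\RR^n$, let $\rho(X)=\sum_{x\in X}e^{-\pi\|x\|^2}$. Let $w\in\Lambda^*$ be random,
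with probability proportional to $e^{-\pi\|w\|^2}$. We use three known facts, valid for every
$\Lambda$ and every $a\in\RR^n$:
\begin{align}
\rho\big(\{x\in\Lambda-a:\|x\|>\sqrt n\}\big)&\le2^{-n}\rho(\Lambda),\label{eq:tail}\\
\EE\,\ip{w}{a}^2&\le\|a\|^2/(2\pi),\label{eq:moment}\\
\EE\cos(2\pi\ip{w}{a})&=\rho(\Lambda-a)/\rho(\Lambda).\label{eq:poisson}
\end{align}
The first two are due to Banaszczyk~\cite{Ban93}, and the third is Poisson summation; see
also~\cite{AR05}. The next lemma is the certificate of Aharonov and Regev~\cite{AR05}, in a form
that avoids cosines.

\begin{lemma}\label{lem:dual}
Let $M=9n^2$. If the instance is far, then there are $w_1,\ldots,w_M\in L^*$ of norm at most
$\sqrt n$ such that $\ip{w_i}{t}\in\ZZ+[1/6,1/2]$ for every $i$, and
$72r^2\sum_iw_iw_i^\top\preceq MI$.
\end{lemma}

\begin{proof}
Let $\Lambda=L/(9r)$ and $a=t/(9r)$, so that $\dist(a,\Lambda)>\sqrt n$. Let $p$ be the
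probability that $\ip{w}{a}$ is at distance at least $1/6$ from $\ZZ$. By~\eqref{eq:tail}
and~\eqref{eq:poisson},
\[
(1-p)/2-p\le\EE\cos(2\pi\ip{w}{a})\le1/32,
\]
so $p\ge5/16$. By~\eqref{eq:tail} for $\Lambda^*$, we have $\|w\|>\sqrt n$ with probability at
most $1/32$. Condition on the event that the distance from $\ZZ$ is at least $1/6$ and
$\|w\|\le\sqrt n$. This event has probability at least $1/4$. By~\eqref{eq:moment}, the
conditional expectation $C$ of $ww^\top$ satisfies $C\preceq(2/\pi)I$.

Take $M$ independent samples from the conditional distribution, and let $C'$ be the average of
their matrices $ww^\top$. The expected squared Frobenius norm of $C'-C$ is at most $n^2/M=1/9$.
So some choice of samples has $C'\preceq(2/\pi+1/3)I\preceq I$. Dividing these samples by $9r$
gives vectors $w_i\in L^*$ with $81r^2\sum_iw_iw_i^\top\preceq MI$. Finally, replace $w_i$ by
$-w_i$ whenever the fractional part of $\ip{w_i}{t}$ exceeds $1/2$.
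\end{proof}

\noindent{\it The two systems.}
Fix $n$ and a bound $b$ on the bit length of the entries of the instance. We represent each
integer below in two's complement, so it is an integer linear form in Boolean variables. The
bits of $B$, $t$ and $r$ are the shared variables $z$.

The \emph{close system} has an unknown $k\in\ZZ^n$. With the abbreviation $e=t-Bk$, it consists
of the inequality
\begin{equation}\label{eq:close}
r^2-\|e\|^2\ge0.
\end{equation}
The \emph{far system} has unknowns $\Delta,E,c_i,\delta_j\in\ZZ$ and $W_i,m_i,v_j\in\ZZ^n$, for
$i\in[M]$ and $j\in[n]$. With the abbreviation $\eta_i=\ip{W_i}{t}-\Delta c_i$, it consists of
\begin{gather}
r\ge1,\qquad\Delta\ge1,\qquad E\ge1,\qquad\delta_j\ge0\quad\text{for all }j\in[n],
\label{eq:far1}\\
B^\top W_i=\Delta m_i\quad\text{for all }i\in[M],\label{eq:far2}\\
6\eta_i-\Delta\ge0,\qquad\Delta-2\eta_i\ge0\quad\text{for all }i\in[M],\label{eq:far3}\\
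E\Big(M\Delta^2I-72r^2\sum_{i}W_iW_i^\top\Big)=\sum_{j}\delta_jv_jv_j^\top.\label{eq:far4}
\end{gather}

\begin{lemma}\label{lem:complete}
If each unknown has a sufficiently large polynomial number of bits in $n$ and $b$, then the
close system is solvable for every close instance, and the far system is solvable for every far
instance.
\end{lemma}

\begin{proof}
For a close instance, let $Bk$ be a closest lattice vector. By Cramer's rule, $k$ has polynomial
bit length.

For a far instance, take the vectors $w_i$ of Lemma~\ref{lem:dual} and put
\[
\Delta=|\det B|,\qquad W_i=\Delta w_i,\qquad m_i=B^\top w_i,\qquad
c_i=\lfloor\ip{w_i}{t}\rfloor.
\]
These are integral, because $L^*=(B^\top)^{-1}\ZZ^n$. They have polynomial bit length, and they
satisfy~\eqref{eq:far2} and~\eqref{eq:far3}. The matrix in parentheses in~\eqref{eq:far4} is
integral and positive semidefinite. Symmetric Gaussian elimination writes it as
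$\sum_j\delta_jv_jv_j^\top$, with rational $\delta_j\ge0$ and rational $v_j$ of polynomial bit
length. Clearing denominators gives $E$ and the integral values of $\delta_j$ and $v_j$.
\end{proof}

\begin{lemma}\label{lem:refute}
There is an absolute constant $D$ such that the union of the two systems has an $\LS^D$
refutation of size polynomial in $n$ and $b$.
\end{lemma}

\begin{proof}
Every polynomial below has constant degree in the Boolean variables and polynomial bit length.
We apply Theorem~\ref{thm:rules} and Lemma~\ref{lem:basic} polynomially many times.

Fix $i$, and let $g_i=c_i-\ip{m_i}{k}$, which is an integer polynomial. We have the identity
\[
\ip{W_i}{e}-(\eta_i+\Delta g_i)=-\ip{B^\top W_i-\Delta m_i}{k}.
\]
By~\eqref{eq:far2} and Lemma~\ref{lem:basic}$(c)$, we derive the equation
$\ip{W_i}{e}=\eta_i+\Delta g_i$, and then the equation $\ip{W_i}{e}^2=(\eta_i+\Delta g_i)^2$.
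Moreover,
\[
36(\eta_i+\Delta g_i)^2-\Delta^2=(6\eta_i-\Delta)(6\eta_i+\Delta)
+72\,\eta_i\Delta\,(g_i^2+g_i)+36\,\Delta(\Delta-2\eta_i)\,g_i^2.
\]
Each factor on the right is derivable, from~\eqref{eq:far1} and~\eqref{eq:far3} or by
Theorem~\ref{thm:rules}$(a)$. So the right-hand side is derivable by
Theorem~\ref{thm:rules}$(c)$. Summing over $i$, we derive
\[
F_1=36\sum_i\ip{W_i}{e}^2-M\Delta^2.
\]
Next, multiply entry $(l,l')$ of~\eqref{eq:far4} by $e_le_{l'}$ and sum over all entries. The
right-hand side becomes $\sum_j\delta_j\ip{v_j}{e}^2$, which is derivable by parts $(a)$ and
$(c)$ of Theorem~\ref{thm:rules}. Hence we derive
\[
F_2=E\Big(M\Delta^2\|e\|^2-72r^2\sum_i\ip{W_i}{e}^2\Big).
\]
Using products and~\eqref{eq:close}, we obtain
\[
F_2+2Er^2F_1+EM\Delta^2\big(r^2-\|e\|^2\big)=-ME\Delta^2r^2.
\]
On the other hand, $E\Delta^2r^2-1$ is derivable from~\eqref{eq:far1} by repeated use of
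$pq-1=(p-1)(q-1)+(p-1)+(q-1)$. A non-negative combination of these two lines is $-1$.
\end{proof}

\subsection{Clauses and degree three: Proof of Theorem~\ref{thm:interpolation}}\label{sub:cnf}

We need two general lemmas. We state them, deduce the results, and then prove them.

\begin{lemma}\label{lem:cnf}
Fix $d$. For every integer polynomial $g$ of degree at most $d$, one can construct in polynomial
time a CNF in the variables of $g$ and new variables, with two properties. An assignment to the
variables of $g$ extends to a satisfying assignment exactly when $g\ge0$, and $g$ is derivable
from the CNF in constant degree.
\end{lemma}

\begin{lemma}\label{lem:three}
Fix $D$. From CNF formulas $\Phi(z,x)$ and $\Psi(z,y)$, one can construct in polynomial time CNF
formulas $\Phi'$ and $\Psi'$ that share only $z$ and have the following properties.
\begin{enumerate}
\item[$(a)$] $\Phi'$ is satisfiable for the same values of $z$ as $\Phi$, and likewise for
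$\Psi'$ and $\Psi$.
\item[$(b)$] Every $\LS^D$ refutation of $\Phi\wedge\Psi$ can be transformed in polynomial time
into an $\LS^3$ refutation of $\Phi'\wedge\Psi'$ whose lines have degree at most two in the
variables of $\Phi'$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:interpolation}]
Apply Lemma~\ref{lem:cnf} to every inequality of the two systems, counting an equation as two
inequalities and using different new variables each time. Let $\Phi$ be the resulting CNF for
the close system and $\Psi$ the one for the far system. By Lemma~\ref{lem:refute},
$\Phi\wedge\Psi$ has a refutation of constant degree and polynomial size. By
Lemma~\ref{lem:three}, $\Phi'\wedge\Psi'$ has an $\LS^3$ refutation of polynomial size. Feasible
interpolation gives an interpolant of size polynomial in $n$ and $b$. By
Lemma~\ref{lem:complete}, it outputs $1$ on every close instance and $0$ on every far instance.
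\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:automatable}]
Given an instance, construct $\Phi'$ and substitute the bits of the instance for $z$. If the
instance is close, the resulting CNF is satisfiable.

If the instance is far, substitute its bits and a satisfying assignment of $\Psi'$ into the
refutation of $\Phi'\wedge\Psi'$. The clauses of $\Psi'$ become non-negative constants, and the
satisfied clauses of $\Phi'$ become $1$-conic. All lines now have degree at most two. So the
resulting CNF has an $\LS^2$ refutation of size at most a fixed polynomial in $n$ and $b$. The
algorithm for weak automatability distinguishes the two cases.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cnf}]
We use the standard encoding by adders. Write $g$ as in~\eqref{eq:normal}, and take the least
integer $\lambda\ge0$ with $2^\lambda\ge c$. Then $g+2^\lambda$ is a non-negative integer
combination of $\tau_1,\ldots,\tau_N$ and $1$. Introduce a variable for each of these, and put
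it in column $k$ whenever digit $k$ of its coefficient is one.

Process the columns from the lowest upwards. While a column has at least two entries, remove
three of them, or two if only two are left. Introduce variables $p,q$ such that $p+2q$ is the sum
of the removed entries, and put $p$ in this column and $q$ in the next one. A column with $\nu$
entries passes on $\lfloor\nu/2\rfloor$ entries, so there are polynomially many steps. At the
end, each non-empty column $k$ has a single entry $o_k$.

The CNF consists of clauses that define each new variable from its inputs, together with the
clause $\bigvee_{k\ge\lambda}o_k$. Each definition involves constantly many variables. By
Lemma~\ref{lem:basic}$(d)$, its defining equation is derivable in constant degree. A linear
combination of these equations is
\[
g+2^\lambda=\sum_k2^ko_k.
\]
The right-hand side is at least $2^\lambda$ exactly when the last clause holds, which proves the
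first property. Also, $\sum_k2^ko_k-2^\lambda$ is $2^\lambda$ times the last clause plus a
non-negative combination of variables. This proves the second property.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
For every set $S$ of between $2$ and $D$ variables among $z,x$, introduce a variable $X_S$. Put
$X_\emptyset=1$ and $X_{\{v\}}=v$. For every variable $v$ among $z,x$ and every $S$ with
$2\le|S\cup\{v\}|\le D$, add to $\Phi$ the clauses
\[
X_S-X_{S\cup\{v\}},\qquad v-X_{S\cup\{v\}},\qquad 1+X_{S\cup\{v\}}-X_S-v.
\]
When $v\in S$, the first and third are $0$ and $1-v$, and we omit them. This defines $\Phi'$.
Define variables $Y_T$ and the formula $\Psi'$ in the same way, using only the variables $y$.
The new clauses hold when each new variable is the product of the variables in its index set,
which proves $(a)$.

Writing $X'=X_{S\cup\{v\}}$, we have
\begin{align*}
vX_S-X'&\equiv v\,(X_S-X')+(1-v)(v-X'),\\
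X'-vX_S&\equiv v\,(1+X'-X_S-v)+(1-v)X'.
\end{align*}
Hence the equation $vX_S=X_{S\cup\{v\}}$ is derivable in degree two. This also holds trivially
when $S\subseteq\{v\}$, and the same argument applies to the variables $Y_T$.

Given a line $p$ of the $\LS^D$ refutation, take its square-free representative. Let $p_{S,T}$
be the coefficient of the monomial whose variables among $z,x$ form the set $S$ and whose
variables among $y$ form the set $T$. Define
\[
\widehat p=\sum_{S,T}p_{S,T}\,X_SY_T.
\]
This polynomial has degree at most one in the variables $X_S$ and at most one in the variables
$Y_T$. We derive $\widehat p$ for each line $p$ in turn. The map $p\mapsto\widehat p$ is linear,
fixes every linear polynomial, and sends the axioms $v^2-v$ to zero. So only rule (LS.3) needs
an argument. If $v$ is among $z,x$, then
\[
\widehat{vp}-v\,\widehat p=\sum_{S,T}p_{S,T}\,\big(X_{S\cup\{v\}}-vX_S\big)Y_T.
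\]
By Lemma~\ref{lem:basic}$(c)$, both the right-hand side and its negative are derivable in degree
three. Adding them to $v\,\widehat p$ and to $(1-v)\,\widehat p$, respectively, gives the
translations of $vp$ and $(1-v)p$. The case where $v$ is among $y$ is symmetric. Every line used
has degree at most three in total, and at most two in the variables of $\Phi'$. The last line is
$-1$, which proves $(b)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANO12} I.~Ab\'io, R.~Nieuwenhuis, A.~Oliveras, E.~Rodr\'iguez-Carbonell and
V.~Mayer-Eichberger. A new look at BDDs for pseudo-Boolean constraints.
\emph{J. Artificial Intelligence Research}, 45, 2012.

\bibitem{AR05} D.~Aharonov and O.~Regev. Lattice problems in NP $\cap$ coNP.
\emph{J. ACM}, 52(5), 2005.

\bibitem{ACG24} N.~Arteche, G.~Carenini and M.~Gray. Quantum automating
$\mathrm{TC}^0$-Frege is LWE-hard. In \emph{CCC}, 2024.

\bibitem{AB04} A.~Atserias and M.~L. Bonet. On the automatizability of resolution and related
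propositional proof systems. \emph{Information and Computation}, 189(2), 2004.

\bibitem{Ban93} W.~Banaszczyk. New bounds in some transference theorems in the geometry of
numbers. \emph{Mathematische Annalen}, 296, 1993.

\bibitem{BW06} A.~Beimel and E.~Weinreb. Monotone circuits for monotone weighted threshold
functions. \emph{Information Processing Letters}, 97(1), 2006.

\bibitem{BDG04} M.~L. Bonet, C.~Domingo, R.~Gavald\`a, A.~Maciel and T.~Pitassi.
Non-automatizability of bounded-depth Frege proofs. \emph{Computational Complexity}, 13, 2004.

\bibitem{BPR00} M.~L. Bonet, T.~Pitassi and R.~Raz. On interpolation and automatization for
Frege systems. \emph{SIAM J. Computing}, 29(6), 2000.

\bibitem{CCT87} W.~Cook, C.~R. Coullard and G.~Tur\'an. On the complexity of cutting-plane
proofs. \emph{Discrete Applied Mathematics}, 18(1), 1987.

\bibitem{FGI21} N.~Fleming, M.~G\"o\"os, R.~Impagliazzo, T.~Pitassi, R.~Robere, L.-Y. Tan and
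A.~Wigderson. On the power and limitations of branch and cut. In \emph{CCC}, 2021.
arXiv:2102.05019.

\bibitem{Goe90} A.~Goerdt. Cutting plane versus Frege proof systems. In \emph{CSL}, 1990.

\bibitem{Gri01} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack.
\emph{Computational Complexity}, 10(2), 2001.

\bibitem{GHP02} D.~Grigoriev, E.~A. Hirsch and D.~V. Pasechnik. Complexity of semialgebraic
proofs. \emph{Moscow Mathematical Journal}, 2(4), 2002.

\bibitem{Hak20} T.~Hakoniemi. Feasible interpolation for polynomial calculus and
sums-of-squares. In \emph{ICALP}, 2020.

\bibitem{HK06} E.~A. Hirsch and A.~Kojevnikov. Several notes on the power of Gomory--Chv\'atal
cuts. \emph{Annals of Pure and Applied Logic}, 141(3), 2006.

\bibitem{HS26} E.~A. Hirsch and D.~Sluch. Further simulations between tropical and linear
programming. arXiv:2611.24548, 2026.

\bibitem{IMP20} R.~Impagliazzo, S.~Mouli and T.~Pitassi. The surprising power of constant depth
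algebraic proofs. In \emph{LICS}, 2020.

\bibitem{KP98} J.~Kraj\'i\v{c}ek and P.~Pudl\'ak. Some consequences of cryptographical
conjectures for $S^1_2$ and EF. \emph{Information and Computation}, 140(1), 1998.

\bibitem{LS91} L.~Lov\'asz and A.~Schrijver. Cones of matrices and set-functions and 0--1
optimization. \emph{SIAM J. Optimization}, 1(2), 1991.

\bibitem{OP19} M.~de~Oliveira Oliveira and P.~Pudl\'ak. Representations of monotone Boolean
functions by linear programs. \emph{ACM Transactions on Computation Theory}, 11(4), 2019.

\bibitem{PS12} T.~Pitassi and N.~Segerlind. Exponential lower bounds and integrality gaps for
tree-like Lov\'asz--Schrijver procedures. \emph{SIAM J. Computing}, 41(1), 2012.

\bibitem{Pud97} P.~Pudl\'ak. Lower bounds for resolution and cutting plane proofs and monotone
computations. \emph{J. Symbolic Logic}, 62(3), 1997.

\bibitem{Pud99} P.~Pudl\'ak. On the complexity of the propositional calculus. In \emph{Sets and
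Proofs}, Cambridge University Press, 1999.

\bibitem{REGR26} S.~F. de~Rezende, D.~Engstr\"om, Y.~Ghannane and K.~Risse. Superpolynomial
length lower bounds for tree-like semantic proof systems with bounded line size.
arXiv:2604.28172, 2026.

\bibitem{She26} K.~Sheshadri. Exponential lower bounds for DAG-like Lov\'asz--Schrijver proofs
with squares. arXiv:2607.23471, 2026.

\bibitem{VVW} V.~Verdugo, J.~Verschae and A.~Wiese. Breaking symmetries to rescue Sum of Squares
in the case of makespan scheduling. arXiv:1811.08539, 2018.

\end{thebibliography}

\end{document}
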